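\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\To}{\mathbb T}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\one}{\mathbf 1}
\newcommand{\CJ}{\mathcal J}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Ran}{Ran}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Lifshitz exponents]{Lifshitz exponents at spectral gap edges of randomly perturbed periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the density of states of an alloy-type perturbation of a periodic operator $-\Delta+W$ in $\R^d$ near the edge of a spectral gap, with no assumption on the Bloch functions. We prove that a Lifshitz tail is present in every dimension. In dimension three we show that the Lifshitz exponent always exists and is rational, and we give a formula for it. We also show that the exponent is not always $d/2$. For $d\ge2$, an arbitrarily small perturbation of $W$ with a larger period cell creates a degenerate edge of prescribed type, and the exponent at such an edge can be arbitrarily close to zero.
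\end{abstract}

\maketitle

\section{Introduction}

Consider the operator
\begin{equation}
H=-\Delta+W
\end{equation}
in $L^2(\R^d)$, where the real potential $W$ is smooth and invariant under a lattice $\Lambda$. We write $\Lambda^\dagger$ for the dual lattice, $\To$ for a cell of $\Lambda$, and $\la_1(k)\le\la_2(k)\le\dots$ for the Bloch eigenvalues. Let $\mu$ be the upper edge of a spectral gap and let $\la(k)$ be the first Bloch eigenvalue above this gap, so that $\min\la=\mu$. We place random impurities at the points of a lattice $\Gamma\supset\Lambda$:
\begin{equation}
H_\om=H+V_\om,\qquad V_\om=\sum_{\gamma\in\Gamma}\om_\gamma u_\gamma,\qquad u_\gamma=u(\cdot-\gamma).
\end{equation}
We make the following standard assumptions.
\begin{itemize}
\item[(i)] The function $u\ge0$ is bounded and compactly supported, and $u\ge c>0$ on some ball.
\item[(ii)] The variables $\om_\gamma\in[0,1]$ are independent and identically distributed, $\Ex\om_\gamma>0$, and $\Prob(\om_\gamma\le t)\ge t^C$ for small $t>0$.
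\item[(iii)] For some $g>0$ and all $t\in[0,1]$, the operator $H+t\sum_\gamma u_\gamma$ has no spectrum in $(\mu-g,\mu)$.
\end{itemize}
Condition (iii) says that the impurities do not close the gap. It holds whenever $u$ is small enough. We put
\begin{equation}
n(E)=|\To|^{-1}\,\Ex\tr\big(\one_\To\one_{[\mu,\mu+E]}(H_\om)\one_\To\big),\qquad
\ell(E)=\frac{\log|\log n(E)|}{|\log E|}.
\end{equation}
The prediction of Lifshitz \cite{Li} is that $n(E)$ behaves like $\exp(-E^{-d/2})$ as $E\downarrow0$. It splits into three statements of increasing strength.

A. There is a Lifshitz tail: $\liminf\ell(E)>0$.

B. There is a Lifshitz exponent: $\ell(E)$ has a positive limit.

C. This limit equals $d/2$.

At the bottom of the spectrum all three are classical, see the survey \cite{KM}. At internal edges Klopp \cite{Kl} proved C when the density of states of $H$ is non-degenerate. Klopp and Wolff \cite{KW} proved B at every edge for $d=2$. For $d\ge3$ we know of no proof of A or B without assumptions on the edge; Seelmann and T\"aufer \cite{ST} obtained localization there by a method that bypasses the tail. Edges are non-degenerate for generic $W$ by a recent theorem of Tao and Yang \cite{TY}, so C holds generically. Whether C holds for every $W$ has, as far as we know, remained open. The degenerate edge constructed in \cite{Sh} needs a magnetic field.

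We prove A in all dimensions and B for $d=3$, and we disprove C for every $d\ge2$. Fix a closed ball $\mathcal B$ whose interior contains a closed cell of $\Lambda^\dagger$, and put
\[
S(E)=\{k\in\mathcal B:\ \la(k)\le\mu+E\}.
\]
Let $v(E)$ be the supremum of the volumes of ellipsoids contained in $S(E)$, and let
\begin{equation}
\alpha=\liminf_{E\downarrow0}\frac{\log|S(E)|}{\log E},\qquad
\kappa=\lim_{E\downarrow0}\frac{\log v(E)}{\log E}.
\end{equation}
We will see that $\kappa$ exists and is rational, and that $0<\alpha\le\kappa\le d/2$.

\begin{thm}\label{tail}
Assume {\rm(i)--(iii)}. In every dimension,
\[
\alpha\le\liminf_{E\downarrow0}\ell(E)\le\limsup_{E\downarrow0}\ell(E)\le\kappa.
\]
If $d\le3$, then $\lim_{E\downarrow0}\ell(E)=\kappa$.
\end{thm}

Our second result rests on an idea of Parnovski and Shterenberg \cite{PS}. They perturb $H$ by a wave $2\ep\cos(\nu\cdot x)$ with rational $\nu$, at the price of passing to a sublattice of periods. To second order, the Bloch function then changes by terms with the small denominators $\la(k)-\la(k\pm\nu)$. In \cite{PS} these terms destroy a degeneracy. We use many such terms together in order to create one.

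\begin{thm}\label{edge}
Let $d\ge2$ and let $W$ be smooth, real and $\Gamma$-periodic. Let $Q$ be a real polynomial such that $Q(-k)=Q(k)$, $Q(0)=0$, and $Q(k)\ge c|k|^r$ near the origin for some $c,r>0$. Then for all $\epsilon>0$ and $s\in\mathbb N$ there are a sublattice $\Lambda\subset\Gamma$ and a smooth real $\Lambda$-periodic potential $V$ with $\|V\|_{C^s}<\epsilon$ and the following property. The operator $-\Delta+W+V$ has a gap whose upper edge $\mu$ is attained by a single Bloch function $\la$, and only at $k=0$ modulo $\Lambda^\dagger$. Moreover,
\[
\la(k)-\mu=c_1Q(Tk)\big(1+O(|k|)\big),\qquad k\to0,
\]
with some $c_1>0$ and some invertible matrix $T$.
\end{thm}

For $Q=\sum_ik_i^{2r_i}$, each small sublevel set of $Q$ lies between two boxes with sides of order $E^{1/(2r_i)}$. Hence $\alpha=\kappa$, and the two theorems give the following.

\begin{cor}\label{cor}
Let $d\ge2$ and let $r_1,\dots,r_d$ be positive integers. Arbitrarily close to any smooth periodic potential there is another one with a gap edge at which, for every perturbation satisfying {\rm(i)--(iii)},
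\[
\lim_{E\downarrow0}\ell(E)=\frac1{2r_1}+\dots+\frac1{2r_d}.
\]
\end{cor}

\begin{rem}
1. For $d\ge4$ we obtain B only when $\alpha=\kappa$, and the general case remains open. The only step that uses $d\le3$ is Lemma \ref{L4}, which relies on the decoupling theorem of Guth, Maldague and Oh \cite{GMO}.

2. The numbers $\alpha$ and $\kappa$ can differ. Take $d=3$ and $Q=q^2+|k|^6$, where $q=k_1^2+k_2^2-k_3^2$. The set $\{Q\le E\}$ has volume of order $E^{2/3}$ and contains a ball of radius $cE^{1/4}$. If $|q|\le\sqrt E$ on the image of the unit ball under an affine map with linear part $T$, then the form $q\circ T$ is $O(\sqrt E)$, so $|\det T|\le CE^{3/4}$. Thus $\alpha=2/3$, while the Lifshitz exponent is $3/4$.

3. The gap in Theorem \ref{edge} is a new one, close to the bottom of the spectrum. We have no lower bound for its length and no upper bound for the index of $\Lambda$. Accordingly, (iii) is guaranteed only for weak disorder.

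4. Several other ideas are borrowed. The reduction of the tail to an uncertainty principle on a large torus follows \cite{Kl,KW}. Successive decoupling and affine rescaling is the usual way to treat degenerate surfaces, see \cite{BD,LY,GMO}. The use of auxiliary levels to produce a prescribed second order term resembles the perturbation gadgets of \cite{KKR}.
\end{rem}

Section \ref{facts} collects the preliminaries and reduces the problem to finite volume. Theorem \ref{tail} is proved in Section \ref{approach}. Theorem \ref{edge} is proved in Section \ref{examples}, which does not depend on the two preceding sections.

\section{General facts}\label{facts}

In this section and the next one, $\mu=0$ and $E>0$ is small. The letters $C,c$ denote positive constants independent of $E$.

Let $H(k)=(D+k)^2+W$, $D=-i\nabla$, act on $\Lambda$-periodic functions. By analytic perturbation theory \cite{Ka}, the compact set $S(0)$ is covered by finitely many open balls with the following property. Near the closure of each ball, the spectral subspace of $H(k)$ for a small interval around $0$ has an analytic orthonormal basis $\phi_i(k,\cdot)$. In this basis $H(k)$ is an analytic matrix $h(k)\ge0$ whose lowest eigenvalue is $\la(k)$. By the theorem of Thomas \cite{Th}, $H$ has no flat bands, so $\det h\not\equiv0$.

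The word \emph{subanalytic} will mean globally subanalytic. A family of sets is subanalytic if its total space is. This class is closed under Boolean operations and projections. We need three further facts, see \cite{DM} for the first two and \cite{LS} for the third.
\begin{itemize}
\item[(S1)] A positive subanalytic function of $E$ equals $cE^\kappa(1+o(1))$ as $E\downarrow0$, with $\kappa$ rational.
\item[(S2)] A compact subanalytic set of dimension at most two is a disjoint union $Z_0\cup Z_1\cup Z_2$. Here $Z_0$ is finite, $Z_j$ is an analytic submanifold of dimension $j$ or is empty, and $Z_0\cup Z_1$ is closed.
\item[(S3)] A Hausdorff limit of compact sets of dimension at most two, taken from one subanalytic family, is subanalytic and has dimension at most two.
\end{itemize}

\begin{lem}
The limit $\kappa$ exists and is rational, and $0<\alpha\le\kappa\le d/2$.
\end{lem}

\begin{proof}
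Locally $\la$ is an ordered eigenvalue of an analytic Hermitian matrix. So the family $S(E)$ and the function $v(E)$ are subanalytic, and (S1) applies. On $S(E)$ we have $|\det h|\le CE$. A sublevel set of a non-zero analytic function has measure bounded by a positive power of the level, so $\alpha>0$. Clearly $v(E)\le|S(E)|$, so $\alpha\le\kappa$. Finally, let $h(k_0)e=0$ with $|e|=1$. The non-negative function $\langle h(k)e,e\rangle$ vanishes at $k_0$, hence $\la(k)\le C|k-k_0|^2$ and $v(E)\ge cE^{d/2}$.
\end{proof}

Let $H^L$ and $H_\om^L$ be the corresponding operators on the torus $\R^d/L\Lambda$, with independent $\om_\gamma$, $\gamma\in\Gamma/L\Lambda$. Let $n_0$ be the number of negative eigenvalues of $H^L$. By (iii) and continuity in $t$, the $n_0$-th eigenvalue of $H^L+\sum u_\gamma$ is at most $-g$. By monotonicity, the $n_0$-th eigenvalue of $H^L_\om$ is at most $-g$ for every $\om$, and the next one is non-negative. Thus $H^L_\om$ has no spectrum in $(-g,0)$. The same is true of $H_\om$, because a compactly supported approximate eigenfunction can be moved to a large torus.

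\begin{lem}\label{finite}
Put $L=\lceil E^{-d-2}\rceil$. Let $\Omega_E$ be the event that some normalized $f\in\Ran\one_{[0,\infty)}(H^L)$ satisfies $\langle H^L_\om f,f\rangle\le C_1E$. For a suitable constant $C_1$,
\[
n(E)\le C\,\Prob(\Omega_E)+C\exp(-E^{-d}).
\]
\end{lem}

\begin{proof}
Let $p=\lceil E^{-d}\rceil$. Let $\chi$ be the probability density on $\R$ proportional to $(s^{-1}\sin(10s/E))^{2p}$, and put $G_0=2\cdot\one_{[-2E,2E]}*\chi$. For $s\ge E$, the mass of $\chi$ outside $[-s,s]$ is at most $C\sqrt p\,(E/10s)^{2p-1}$. Therefore $0\le G_0\le2$, $G_0\ge1$ on $[-E,E]$, and
\[
G_0(s)\le Ce^{-p}(1+|s|)^{-2d}\qquad\text{for }|s|\ge3E.
\]
The Fourier transform of $G_0$ is supported in $[-20p/E,20p/E]$.

Fix $s_0\ge1$ with $H+s_0^2\ge1$, and put $G(s)=G_0(s-s_0)+G_0(s+s_0)$. Then
\[
\one_{[0,E]}(H_\om)\le G\Big(\sqrt{H_\om+s_0^2}\Big).
\]
The function $G$ is even and $20p/E=o(L)$. By finite speed of propagation for the wave equation, the compression of the right-hand side to $\To$ does not change when we pass to the torus. Translation invariance now gives
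\[
n(E)\le CL^{-d}\,\Ex\tr G\Big(\sqrt{H^L_\om+s_0^2}\Big).
\]
By Weyl's bound, the eigenvalues outside $[-C_1E,C_1E]$ contribute at most $CL^de^{-p}$ to the trace, and the others contribute at most $CL^d$. The latter are present only if the eigenvalue with number $n_0+1$ is at most $C_1E$. The subspace $\Ran\one_{[0,\infty)}(H^L)$ has codimension $n_0$, so in that case $\Omega_E$ occurs by the min-max principle.
\end{proof}

We will use two known inequalities.

\emph{Talagrand's inequality} \cite{Ta}. Let $\Phi$ be a convex or concave function of independent variables with values in $[0,1]$, with Euclidean Lipschitz constant $\sigma$ and median $M$. Then $\Prob(|\Phi-M|\ge t)\le4\exp(-t^2/16\sigma^2)$.

\emph{The matrix Chernoff bound} \cite{Tr}. Let $X_\gamma$ be independent Hermitian matrices of size $p$ with $0\le X_\gamma\le R$ and $\sum\Ex X_\gamma\ge c_0>0$. Then the lowest eigenvalue of $\sum X_\gamma$ is at most $c_0/2$ with probability at most $p\exp(-c_0/8R)$.

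\section{The tail: main tools}\label{approach}

\subsection{The bound from below}

An ellipsoid in $S(E)$ gives a trial function living on the dual ellipsoid. Some care is needed because several bands may meet at the edge.

\begin{lem}\label{below}
In every dimension, $\limsup\ell(E)\le\kappa$.
\end{lem}

\begin{proof}
Fix $\ep\in(0,1/4)$. Take an ellipsoid of volume at least $v(E)/2$ in $S(E)$ and shrink it about its centre by the factor $E^\ep$. We obtain an ellipsoid $B=\{k_1+Tz:|z|\le1\}$ with
\[
\|T\|\le CE^\ep,\qquad|\det T|\ge cE^{\kappa+d\ep}.
\]
It lies in one of the balls of Section \ref{facts} and contains a ball of radius $E^d$.

The adjugate matrix $\adj h$ is analytic and not identically zero, so it vanishes to bounded order. Hence $M:=\max_B\|\adj h\|\ge E^C$. On $B$ we have
\[
\|h\adj h\|=\det h=\la\,\|\adj h\|\le EM.
\]
Choose a column of $\adj h$ whose length reaches $cM$ on $B$. Let $\psi$ be its Taylor polynomial at $k_1$. We take the degree so large, depending only on $\ep$, that the error on $B$ is at most $EM$. Then
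\[
cM\le\max_B|\psi|\le2M,\qquad\max_B|h\psi|\le CEM.
\]
As a function of $z$, $\psi$ is a polynomial of bounded degree. So all its derivatives in $z$ are $O(M)$ on the unit ball.

Fix a non-zero smooth function $\chi$ supported in the unit ball, and put
\[
f(x)=\int\chi\big(T^{-1}(k-k_1)\big)\sum_i\psi_i(k)\phi_i(k,x)e^{ik\cdot x}\,dk.
\]
By the Floquet--Plancherel formula, $\|f\|^2$ is of order $M^2|\det T|$, and $\|Hf\|\le CE\|f\|$. Integration by parts in $z$ gives, for all $l$ and all $\gamma\in\Lambda$,
\[
\|f\|_{H^1(\To+\gamma)}\le C_l|\det T|^{1/2}(1+|T^t\gamma|)^{-l}\|f\|.
\]
So the $H^1$-norm of $f$ outside $\{|T^tx|\le E^{-\ep}\}$ is $O(E^\infty)\|f\|$. We cut $f$ off to the unit neighbourhood of this ellipsoid, and the bound $\|Hf\|\le CE\|f\|$ survives. The support of $f$ now meets at most $J=CE^{-\kappa-2d\ep}$ cells and at most $J$ impurities.

By (ii), with probability at least $E^{CJ}$ all these impurities have $\om_\gamma\le E$. Then $\|H_\om f\|\le C_2E\|f\|$. Since $H_\om$ has no spectrum in $(-g,0)$, it follows that
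\[
\big\langle\one_{[0,2C_2E]}(H_\om)f,f\big\rangle\ge\tfrac34\|f\|^2.
\]
So the trace of this projection over the $J$ cells is at least $3/4$, and $n(2C_2E)\ge cJ^{-1}E^{CJ}$. It remains to let $\ep\to0$.
\end{proof}

\subsection{The bound from above}

For a bounded measurable set $S\subset\R^d$, put
\[
A(S)=\sup\big\{\|F\|_{L^4}/\|F\|_{L^2}:\ F\ne0,\ \hat F=0\text{ outside }S\big\}.
\]
This quantity is monotone and subadditive in $S$, and
\begin{equation}\label{A}
A(TS+b)=|\det T|^{1/4}A(S),\qquad A(S)\le C|S|^{1/4}.
\end{equation}

\begin{lem}\label{above}
In every dimension,
\[
n(E)\le C\exp\big(-cA(S(CE))^{-4}\big)+C\exp(-E^{-d}).
\]
\end{lem}

\begin{proof}
We estimate $\Prob(\Omega_E)$. Let $P=\one_{[0,KE]}(H^L)$, where the large constant $K$ will be chosen below. We may assume $P\neq0$, since otherwise $\Omega_E$ is empty for $K\ge C_1$. Put
\[
\Phi(\om)=\min\{\langle V_\om f,f\rangle:\ f\in\Ran P,\ \|f\|=1\}.
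\]

Step 1. The mean potential.

There is $c_0>0$, independent of $K$, such that $P(\Ex V_\om)P\ge c_0P$ once $KE$ is small. Indeed, $\Ex V_\om$ is periodic, so this can be checked in each fibre. If it failed, compactness would give a non-zero solution of $H(k)\phi=0$ vanishing on a ball. This contradicts unique continuation.

Let $f$ be as in the definition of $\Omega_E$. Then $\|f-Pf\|^2\le C_1/K$, and
\[
\langle V_\om Pf,Pf\rangle\le2C_1E+2\|V_\om\|_\infty C_1/K.
\]
We fix $K$ so large that $\Omega_E$ implies $\Phi\le c_0/4$ for small $E$.

Step 2. The Lipschitz constant.

The function $\Phi$ is concave. Its Lipschitz constant is at most $\sigma$, where
\[
\sigma^2=\max\Big\{\sum_\gamma\langle u_\gamma f,f\rangle^2:\ f\in\Ran P,\ \|f\|=1\Big\}.
\]
We claim that
\begin{equation}\label{sigma}
\sigma\le CA(S(2KE))^2.
\end{equation}
Fix $x\in\To$. The sequence $a(\gamma)=f(x+\gamma)$, $\gamma\in\Lambda/L\Lambda$, is a trigonometric sum $\sum a_ke^{ik\cdot\gamma}$. Its frequencies $k\in L^{-1}\Lambda^\dagger$ lie in $S(KE)$ and in one cell of $\Lambda^\dagger$. Let $\zeta$ be a Schwartz function with compactly supported Fourier transform and $|\zeta|\ge1$ on $\To$. Put
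\[
F(y)=\zeta(y/L)\sum a_ke^{ik\cdot y}.
\]
Since $\la$ is Lipschitz and $1/L=o(E)$, $\hat F$ vanishes outside $S(2KE)$. The terms of this sum have boundedly overlapping spectra, so $\|F\|_{L^2}\le C\|a\|_{\ell^2}$. By the Plancherel--P\'olya inequality, $\|a\|_{\ell^4}\le C\|F\|_{L^4}$. Hence $\|a\|_{\ell^4}\le CA(S(2KE))\|a\|_{\ell^2}$. By Minkowski's inequality,
\[
\Big(\sum_{\gamma\in\Lambda/L\Lambda}\|f\|^4_{L^2(\To+\gamma)}\Big)^{1/2}
\le\int_\To\|f(x+\cdot)\|^2_{\ell^4}\,dx\le CA(S(2KE))^2\|f\|^2,
\]
and \eqref{sigma} follows.

Step 3. Concentration.

By \eqref{A}, \eqref{sigma} and $\alpha>0$, $\sigma$ is bounded by a positive power of $E$. The matrices $\om_\gamma Pu_\gamma P$ have norm at most $\sigma$ and size at most $CL^d$. The matrix Chernoff bound therefore shows that the median of $\Phi$ is at least $c_0/2$. Talagrand's inequality gives
\[
\Prob(\Omega_E)\le\Prob(\Phi\le c_0/4)\le4\exp(-c/\sigma^2).
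\]
We conclude by Lemma \ref{finite}.
\end{proof}

Lemma \ref{above} and \eqref{A} give $\liminf\ell\ge\alpha$. Together with Lemma \ref{below}, this proves the first part of Theorem \ref{tail}.

\subsection{Dimension three}

Here we replace $|S|$ in \eqref{A} by $v(S)$, the supremum of the volumes of ellipsoids contained in $S$. We need the following result.

\begin{thm}[Guth, Maldague and Oh \cite{GMO}]\label{gmo}
Let $\varphi$ be a smooth function on $\R^2$ and let $\ep>0$. There is a constant $C$ such that for every $\delta\in(0,1/2)$ one can find a family of parallelograms $R\subset\R^2$ with the following properties. Each point lies in at most $C\log(1/\delta)$ of them. On each of them, $\varphi$ is within $C\delta$ of an affine function. If $\hat F$ is supported in $\{(y,t):y\in[0,1]^2,\ |t-\varphi(y)|\le\delta\}$, then
\[
\|F\|_{L^4}\le C\delta^{-\ep}\Big(\sum_R\|F_R\|_{L^4}^2\Big)^{1/2},
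\]
where $F_R$ is the Fourier restriction of $F$ to $R\times\R$.
\end{thm}

\begin{lem}\label{L4}
Let $S(E)$ be a subanalytic family of compact subsets of a fixed ball in $\R^3$, each with non-empty interior. For every $\ep\in(0,1/4)$,
\[
A(S(E))\le C_\ep\,v(S(E))^{1/4-\ep}.
\]
\end{lem}

\begin{proof}
Let $B_1$ be the closed unit ball. For an ellipsoid $B$, write $[B]=|B|/|B_1|$. The sets $\Psi^{-1}(S(E))\cap B_1$, where $\Psi$ runs over all invertible affine maps, form a subanalytic family $\mathcal S$. For $S\in\mathcal S$, put
\[
a(S)=\sup\big\{[B]^{-\ep}A(S\cap B):\ B\text{ is an ellipsoid},\ [B]\le1/2\big\}.
\]
This is finite by \eqref{A}.

Step 1. Neighbourhoods of a surface.

By a patch we mean the graph of a smooth function over a square, in some orthogonal coordinates. Let $N_\delta$ be the vertical $\delta$-neighbourhood of a fixed patch. For small $\delta$ and all $S\in\mathcal S$,
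\begin{equation}\label{patch}
A(S\cap N_\delta)\le C\delta^{\ep/2}a(S),
\end{equation}
where $C$ does not depend on $S$ or $\delta$. To see this, apply Theorem \ref{gmo} with $\ep/4$ in place of $\ep$. Each $\hat F_R$ is supported in the intersection of $S\subset B_1$ with a slab of width $C\delta$. This intersection lies in an ellipsoid with $[B]\le C\delta$, so
\[
\|F_R\|_{L^4}\le(C\delta)^\ep a(S)\|F_R\|_{L^2}.
\]
Since $\sum\|F_R\|^2_{L^2}\le C\log(1/\delta)\|F\|^2_{L^2}$, we obtain \eqref{patch}.

Step 2. Thin sets.

We claim that there is $v_0>0$ such that
\begin{equation}\label{thin}
A(S)\le a(S)/2\qquad\text{for all }S\in\mathcal S\text{ with }v(S)\le v_0.
\end{equation}
Suppose not, and take sets $S_l\in\mathcal S$ with $v(S_l)\to0$ that violate this inequality. Their boundaries belong to one subanalytic family and have dimension at most two. Along a subsequence they converge in the Hausdorff metric to a set $Z$. By (S3), $Z$ has a decomposition as in (S2). The radius of the largest ball in $S_l$ tends to zero. So every neighbourhood of $Z$ contains $S_l$ for large $l$.

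We construct a neighbourhood in three stages. Let $O_0$ be the union of small open balls around the points of $Z_0$. If the radii are small enough, then $A(S\cap O_0)\le a(S)/6$ for all $S\in\mathcal S$, by the definition of $a$. Next, $Z_1\setminus O_0$ is a compact subset of a smooth curve, so it is covered by the interiors of finitely many patches. By \eqref{patch}, it has an open neighbourhood $O_1$ with $A(S\cap O_1)\le a(S)/6$. Finally, $Z\setminus(O_0\cup O_1)$ is a compact subset of $Z_2$, and we obtain $O_2$ in the same way. For large $l$ we have $S_l\subset O_0\cup O_1\cup O_2$. Hence $A(S_l)\le a(S_l)/2$, a contradiction.

Step 3. Iteration.

For an ellipsoid $B$, put $b(B)=[B]^{-\ep}A(S(E)\cap B)$. Suppose that $[B]\ge v(S(E))/v_0$, and write $B=\Psi(B_1)$. Then \eqref{thin} applies to $\Psi^{-1}(S(E))\cap B_1$. Returning to the original coordinates by means of \eqref{A}, we find an ellipsoid $B'$ with
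\[
[B']\le[B]/2,\qquad b(B)\le b(B').
\]
We start from the fixed ball that contains all $S(E)$. After finitely many steps we reach an ellipsoid with $[B]<v(S(E))/v_0$. For this ellipsoid, \eqref{A} gives $b(B)\le C[B]^{1/4-\ep}$, and the lemma follows.
\end{proof}

For $d=3$, Lemmas \ref{above} and \ref{L4} give $\liminf\ell\ge\kappa(1-4\ep)$ for every small $\ep$. For $d<3$ we apply Lemma \ref{L4} to $S(E)\times[0,1]^{3-d}$; this changes $A$ and $v$ only by bounded factors. In view of Lemma \ref{below}, Theorem \ref{tail} is proved.

\section{Counter-examples}\label{examples}

We first obtain the required edge for a Fourier multiplier on $\Z^d$. We then pass to a Schr\"odinger operator through several approximations. A degenerate edge does not survive approximation, so we keep a set of free parameters and readjust them after each step.

Increasing $r$ if necessary, we assume that $r$ is an even integer and $r\ge\deg Q$. For a smooth even function $f$, let $\CJ f$ be the sum of the terms of degrees $2,4,\dots,r$ in its Taylor series at $0$. We regard $\CJ f$ as an element of the space of even polynomials of degree at most $r$ without constant term.

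Consider a family of real periodic self-adjoint operators depending analytically on a finite-dimensional parameter $m$. The Bloch eigenvalues $\la_j(k,m)$ are even in $k$, and we put $\la_0=-\infty$. We call the family \emph{admissible} if for some $j$ and $m^0$ the following conditions hold.
\begin{itemize}
\item[(a)] $\max_k\la_{j-1}(k,m^0)<\la_j(0,m^0)<\la_{j+1}(0,m^0)$.
\item[(b)] $\la_j(k,m^0)>\la_j(0,m^0)$ for all $k$ outside the dual lattice.
\item[(c)] $\CJ\la_j(\cdot,m^0)$ is a positive multiple of $Q$, and the map $m\mapsto\CJ\la_j(\cdot,m)$ is a submersion at $m^0$.
\end{itemize}
If $j>1$, the operator with $m=m^0$ then has an edge as in Theorem \ref{edge}. Indeed, the Taylor remainder is $O(|k|^{r+1})$, while $Q\ge c|k|^r$.

We say that a sequence of families with the same lattice of periods \emph{converges} to an admissible family if the following is true after an increasing affine change of energy and a shift of the numbering. The eigenvalues $\la_{j-1},\la_j,\la_{j+1}$ converge uniformly for real $k$ and for $m$ near $m^0$. In addition, $\la_j$ converges uniformly on a fixed complex neighbourhood of $(0,m^0)$.

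\begin{lem}\label{stable}
In such a sequence, all families from some point on are admissible.
\end{lem}

\begin{proof}
The maps $m\mapsto\CJ\la_j$ converge in $C^1$. By the implicit function theorem, there are points $m^l\to m^0$ at which (c) holds for the $l$-th family, with the same multiple of $Q$. The Taylor remainders are $O(|k|^{r+1})$ uniformly in $l$. This gives (b) in a fixed neighbourhood of the origin. Outside it, (b) follows from uniform convergence, and so does (a).
\end{proof}

\subsection{The main idea}

Put $\theta(k)=3d-2\sum_i\cos k_i>0$. Let $\nu$ run over the $N^d$ elements of $(2\pi/N)\Z^d$ modulo $2\pi\Z^d$. For $m=(m_\nu)$ with all $m_\nu>0$, put
\begin{equation}\label{Z}
Z_m(k)=\frac12\sum_\nu m_\nu\Big(\frac1{\theta(k+\nu)}+\frac1{\theta(k-\nu)}\Big).
\end{equation}
Each term is of the kind used in \cite{PS}. It is the second order correction to a flat band that is coupled, by a wave of frequency $\nu$, to a band lying $\theta(k)$ below it.

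A single wave would also produce terms that shift $k$ by $\pm2\nu$. To cancel them, we use a cosine and a sine for each $\nu$. Let $g_1,\dots,g_n$, where $n=2N^d$, be the functions
\[
\sqrt{m_\nu}\cos(\nu\cdot\gamma),\qquad\sqrt{m_\nu}\sin(\nu\cdot\gamma),\qquad\gamma\in\Z^d.
\]
Writing $f(D)$ for the Fourier multiplier on $\ell^2(\Z^d)$ with symbol $f$, we have
\begin{equation}\label{identity}
\sum_{a=1}^ng_a\,\theta(D)^{-1}g_a=Z_m(D).
\end{equation}

\begin{lem}\label{multiplier}
For large $N$, the family $Z_m(D)$, regarded as $N\Z^d$-periodic, is admissible with $j=1$.
\end{lem}

\begin{proof}
The map $\CJ$ is surjective on real even trigonometric polynomials: one replaces each $k_i$ by a Taylor polynomial of $\arcsin$, evaluated at $\sin k_i$. Choose a finite-dimensional space $\mathcal T$ of such polynomials on which $\CJ$ is bijective. Choose also such a polynomial $F$ with $F(0)=0$ and $\CJ F=Q$. After adding a large multiple of $(\sum_i(1-\cos k_i))^r$, we have $F\ge c|k|^r$ on $[-\pi,\pi]^d$.

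The Neumann series shows that all Fourier coefficients of $1/\theta$ are positive. For a real even trigonometric polynomial $f$, let $f^\sharp$ be obtained by dividing the Fourier coefficients of $f$ by those of $1/\theta$. Put $m_\nu(f)=N^{-d}f^\sharp(\nu)$. Then \eqref{Z} is a Riemann sum for the convolution of $f^\sharp$ with $1/\theta$. Hence $Z_{m(f)}\to f$ in $C^\infty$ as $N\to\infty$.

Fix a constant $C$ with $(F+C)^\sharp>0$. For large $N$, the linear map $f\mapsto\CJ Z_{m(f)}$ is bijective on $\mathcal T$, with bounded inverse. So there are $f_N\in\mathcal T$, $f_N\to0$, such that $m^0=m(F+C+f_N)$ has positive entries and satisfies $\CJ Z_{m^0}=Q$. Consequently,
\[
Z_{m^0}(k)-Z_{m^0}(0)=F(k)+o(1)|k|^{r+1}\ge c|k|^r/2\qquad\text{on }[-\pi,\pi]^d.
\]
The Bloch eigenvalues of $Z_m(D)$ are the numbers $Z_m(k+\nu)$. So (a), (b) and (c) hold.
\end{proof}

From now on $N$ and $n$ are fixed.

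\subsection{How to produce the auxiliary bands}

To realize \eqref{identity} we need one almost flat band and $n$ much wider bands, all at nearly the same energy. We take them from a separable operator.

For real $p\in L^2(0,1)$, let $y_1,y_2$ solve $-y''+py=zy$ with $y_1(0)=y_2'(0)=1$ and $y_1'(0)=y_2(0)=0$. Let $z_1<z_2<\dots$ be the Dirichlet eigenvalues. We use the following facts from \cite{PT}. Every increasing sequence with $z_l=\pi^2l^2$ for large $l$ is the Dirichlet spectrum of some $p$. The squares of finitely many Dirichlet eigenfunctions are linearly independent. Finally,
\begin{equation}\label{product}
y_2(1,z)=\prod_{l\ge1}\frac{z_l-z}{\pi^2l^2}.
\end{equation}
We call $w=1/\partial_zy_2(1,z_l)$ the \emph{weight} of the eigenvalue $z_l$. It is positive for even $l$.

\begin{lem}\label{cube}
For each small $\eta>0$ there are real $p_1,\dots,p_d\in L^2(0,1)$ with the following properties.

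{\rm1.} The Dirichlet operator $-\Delta+\sum_ip_i(x_i)$ on the unit cube has an eigenvalue $E_*$ of multiplicity $n+1$, with orthonormal eigenfunctions $\Phi_a=\prod_i\phi_a^i(x_i)$, $a=0,\dots,n$.

{\rm2.} The products $\Phi_a\Phi_b$, $a\le b$, are linearly independent.

{\rm3.} As $\eta\to0$, the weights $w_a^i$ of the one-dimensional eigenfunctions $\phi_a^i$ satisfy $w_0^i=O(1)$ and $\eta w_a^i\to1$ for $a\ge1$.
\end{lem}

\begin{proof}
Choose negative numbers $E_*$ and $e_a^i$, where $0\le a\le n$ and $2\le i\le d$, and positive numbers $b^1,\dots,b^d$. We require that these numbers and $\pi^2$ be linearly independent over $\mathbb Q$. Put $e_a^1=E_*-\sum_{i\ge2}e_a^i$. We arrange that $e_a^1<0$, and that $b^i$ is smaller than the distances between the numbers $e_a^i$. Let $p_i$ have the Dirichlet eigenvalues
\[
e_0^i-b^i,\quad e_0^i,\qquad e_a^i-\eta b_a^i,\quad e_a^i\quad(1\le a\le n),\qquad\pi^2l^2\quad(l>2n+2),
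\]
where $b_a^i>0$ are constants. Each $e_a^i$ has an even index. By \eqref{product}, the weight of $e_0^i$ has a finite limit as $\eta\to0$. For $a\ge1$, the weight of $e_a^i$ is asymptotic to $c_a^i/(\eta b_a^i)$, where $c_a^i>0$ does not depend on the constants $b_a^i$. Taking $b_a^i=c_a^i$, we get property 3.

At $\eta=0$, rational independence shows that a sum of $d$ eigenvalues, one for each $i$, equals $E_*$ only if it is $\sum_ie_a^i$ for some $a$. Replacing any $e_a^i$ by $e_a^i-\eta b_a^i$ makes such a sum smaller. This gives property 1 for small $\eta>0$.

To get property 2, we fix $\eta$ and modify $p_1$. Replace it on a short interval $(0,t)$ by a constant $p_*<\min_ae_a^1$. The change is small in $L^2$. Since the squares $(\phi_a^1)^2$ are linearly independent, the implicit function theorem lets us restore the eigenvalues $e_a^1$ exactly. We do this by adding a small combination of fixed functions from $C_0^\infty(0,1)$. For small $t$, properties 1 and 3 persist.

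Near $0$, the function $\phi_a^1$ is now a multiple of $\sin(\xi_ax)$, where $\xi_a=(e_a^1-p_*)^{1/2}$. As functions of $p_*$, the $\xi_a$ are linearly independent. So we can choose $p_*$ such that the sums $\xi_a+\xi_b$, $a\le b$, differ from each other and from all differences $\xi_a-\xi_b$. Then the products $\phi_a^1\phi_b^1$ are linearly independent, and therefore so are the $\Phi_a\Phi_b$.
\end{proof}

Define an $N\Z^d$-periodic operator $\mathcal M_m$ on $\ell^2(\Z^d;\C^{n+1})$ by
\begin{align*}
(\mathcal M_mf)_0&=2\sum_iw_0^i\cos(D_i)f_0+\eta^{-3/4}\sum_{a\ge1}g_af_a,\\
(\mathcal M_mf)_a&=\Big(2\sum_iw_a^i\cos(D_i)-3d\eta^{-1}\Big)f_a+\eta^{-3/4}g_af_0,\qquad a\ge1.
\end{align*}

\begin{lem}\label{matrix}
For small $\eta$, the family $\mathcal M_m$ is admissible with $j>1$.
\end{lem}

\begin{proof}
The fibres of $\mathcal M_m$ are finite matrices, entire in $k$. The diagonal block with $a=0$ is $O(1)$, and the blocks with $a\ge1$ equal $-\eta^{-1}(\theta(D)+o(1))$. So the lowest $nN^d$ eigenvalues of $\eta^{1/2}\mathcal M_m$ tend to $-\infty$. For bounded $z$, identity \eqref{identity} shows that the Schur complement of $\eta^{1/2}\mathcal M_m-z$ on the component $a=0$ equals
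\[
Z_m(D)-z+o(1).
\]
This holds uniformly for $k$ in a complex neighbourhood of $\R^d$ and $m$ in a complex neighbourhood of $m^0$. By Rouch\'e's theorem, the remaining $N^d$ eigenvalues converge to those of $Z_m(D)$ in the required sense. We conclude by Lemmas \ref{stable} and \ref{multiplier}.
\end{proof}

We fix such an $\eta$.

\begin{lem}\label{schr}
There is an admissible family $-\Delta+U_m$ with $j>1$ and smooth real $N\Z^d$-periodic potentials $U_m$.
\end{lem}

\begin{proof}
Extend the $p_i$ periodically. For $\tau>0$, consider the operator
\[
H_\tau=-\Delta+\sum_{i=1}^d\Big(p_i(x_i)+\tau^{-1}\sum_{l\in\Z}\delta(x_i-l)\Big),
\]
defined by its quadratic form. For each one-dimensional summand, the Bloch eigenvalues are the roots of
\[
y_2(1,z)=\tau\big(2\cos k-y_1(1,z)-y_2'(1,z)\big).
\]
As $\tau\downarrow0$, they converge to the Dirichlet eigenvalues. The root near a Dirichlet eigenvalue $e$ of weight $w$ is analytic in $(\tau,k)$ and equals
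\[
e+\tau(2w\cos k+\mathrm{const})+O(\tau^2).
\]
On $(0,1)$, the corresponding Bloch solution is $y_2+by_1$ with
\[
b=\tau\,\frac{1-e^{-ik}y_2'(1)}{1+\tau e^{-ik}y_1'(1)}=O(\tau).
\]
It follows that $H_\tau$ has exactly $n+1$ bands near $E_*$. They have the form
\[
E_*+\tau\Big(c_a+2\sum_iw_a^i\cos k_i\Big)+O(\tau^2)
\]
with some constants $c_a$. On the unit cube, their Bloch functions are $\Phi_a+O(\tau)$. The rest of the spectrum stays at a positive distance from $E_*$.

By property 2 of Lemma \ref{cube}, every real symmetric matrix has the form $(\langle q\Phi_a,\Phi_b\rangle)$, where $q$ is smooth and compactly supported in the open cube. We can choose $q$ to depend linearly on the matrix. Doing this in each cube $\gamma+(0,1)^d$, we obtain a smooth $N\Z^d$-periodic potential $q_m$ with the following matrix in the cube $\gamma$. The entries $(0,a)$ and $(a,0)$ are $\eta^{-3/4}g_a(\gamma)$ for $a\ge1$. The diagonal entries are $-c_0$ for $a=0$ and $-c_a-3d\eta^{-1}$ for $a\ge1$. All other entries are zero.

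Regard $H_\tau+\tau q_m$ as $N\Z^d$-periodic. In each fibre, take the Schur complement with respect to the span of the $(n+1)N^d$ Bloch functions of $H_\tau$ with energy near $E_*$. The complementary subspace contributes $O(\tau^2)$. So at the energy $E_*+\tau z$, with $z$ bounded, this Schur complement equals
\[
\tau\big(\mathcal M_m(k)-z+O(\tau)\big).
\]
The estimate is uniform for real $k$, and also for complex $(k,m)$ near $(0,m^0)$. For the latter, note that the $\delta$-terms are non-negative, so the terms containing $k$ are form-bounded uniformly in $\tau$. Thus the families $H_\tau+\tau q_m$ converge to $\mathcal M_m$. By Lemmas \ref{stable} and \ref{matrix}, they are admissible for small $\tau$.

Fix such a $\tau$, and mollify the $p_i$ and the $\delta$-functions. The corresponding quadratic forms converge in norm on $H^1$ of the period cell. So the mollified families converge to $H_\tau+\tau q_m$, see \cite{Ka}, and Lemma \ref{stable} applies once more.
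\end{proof}

\subsection{How to make the perturbation small by changing the lattice}

We now prove Theorem \ref{edge}. Let $E_0$ be the bottom of the spectrum of $-\Delta+W$, and let $\psi_0>0$ be the periodic ground state. Put $\varrho=\psi_0^2$, normalized to have mean one, and let $A_*$ be the homogenized matrix of $-\operatorname{div}\varrho\nabla$. Choose matrices $T_l$ with columns in $\Gamma$ such that $T_l/l\to A_*^{1/2}$ as $l\to\infty$. With $U_m$ from Lemma \ref{schr}, put
\[
V_{l,m}(x)=l^{-2}U_m(T_l^{-1}x).
\]
This potential is periodic with respect to $\Lambda=NT_l\Z^d\subset\Gamma$. Its $C^s$-norm is $O(l^{-2})$ for every $s$, uniformly for $m$ near $m^0$.

Conjugate by $\psi_0$ and pass to the variable $y=T_l^{-1}x$. Then $l^2(-\Delta+W+V_{l,m}-E_0)$ becomes the $N\Z^d$-periodic operator
\[
-\varrho_l^{-1}\operatorname{div}\big(\varrho_lB_l\nabla\big)+U_m,\qquad
\varrho_l(y)=\varrho(T_ly),\qquad B_l=l^2T_l^{-1}(T_l^{-1})^t.
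\]
The homogenized principal coefficient is $\lim l^2T_l^{-1}A_*(T_l^{-1})^t=I$. By the classical theorem of periodic homogenization \cite{JKO}, for fixed real $(k,m)$ each Bloch eigenvalue of this operator converges to the corresponding eigenvalue of $-\Delta+U_m$.

The fibre forms are polynomial in $k$ and analytic in $m$, and they are bounded and coercive on $H^1$ uniformly in $l$. Hence the eigenvalues are equicontinuous, and the convergence is uniform. At $(0,m^0)$, the eigenvalue $\la_j$ stays separated from its neighbours. So it is holomorphic and bounded on a complex neighbourhood of this point that does not depend on $l$. By Vitali's theorem, it converges on a smaller such neighbourhood.

By Lemma \ref{stable}, the family is admissible with $j>1$ for large $l$, at some point $m^l\to m^0$. The potential $V=V_{l,m^l}$ then has all the properties stated in Theorem \ref{edge}, with $T=T_l^t$. \qed

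\begin{thebibliography}{GMO}

\bibitem[BD]{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem[DM]{DM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).

\bibitem[GMO]{GMO} L. Guth, D. Maldague and C. Oh, \emph{$l^2$ decoupling theorem for surfaces in $\R^3$}, arXiv:2403.18431.

\bibitem[JKO]{JKO} V. Jikov, S. Kozlov and O. Oleinik, \emph{Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.

\bibitem[Ka]{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1995.

\bibitem[KKR]{KKR} J. Kempe, A. Kitaev and O. Regev, \emph{The complexity of the local Hamiltonian problem}, SIAM J. Comput. 35 (2006).

\bibitem[KM]{KM} W. Kirsch and B. Metzger, \emph{The integrated density of states for random Schr\"odinger operators}, Proc. Sympos. Pure Math. 76 (2007).

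\bibitem[Kl]{Kl} F. Klopp, \emph{Internal Lifshits tails for random perturbations of periodic Schr\"odinger operators}, Duke Math. J. 98 (1999); correction, 109 (2001).

\bibitem[KW]{KW} F. Klopp and T. Wolff, \emph{Lifshitz tails for 2-dimensional random Schr\"odinger operators}, J. Anal. Math. 88 (2002).

\bibitem[LY]{LY} J. Li and T. Yang, \emph{Decoupling for smooth surfaces in $\R^3$}, arXiv:2110.08441.

\bibitem[Li]{Li} I. M. Lifshitz, \emph{Structure of the energy spectrum of impurity bands in disordered solid solutions}, Soviet Phys. JETP 17 (1963).

\bibitem[LS]{LS} J.-M. Lion and P. Speissegger, \emph{A geometric proof of the definability of Hausdorff limits}, Selecta Math. 10 (2004).

\bibitem[PS]{PS} L. Parnovski and R. Shterenberg, \emph{Perturbation theory for spectral gap edges of 2D periodic Schr\"odinger operators}, J. Funct. Anal. 273 (2017).

\bibitem[PT]{PT} J. P\"oschel and E. Trubowitz, \emph{Inverse Spectral Theory}, Academic Press, 1987.

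\bibitem[ST]{ST} A. Seelmann and M. T\"aufer, \emph{Band edge localization beyond regular Floquet eigenvalues}, Ann. Henri Poincar\'e 21 (2020).

\bibitem[Sh]{Sh} R. Shterenberg, \emph{An example of a periodic magnetic Schr\"odinger operator with degenerate lower edge of the spectrum}, St. Petersburg Math. J. 16 (2005).

\bibitem[Ta]{Ta} M. Talagrand, \emph{A new look at independence}, Ann. Probab. 24 (1996).

\bibitem[TY]{TY} Z. Tao and M. Yang, \emph{Band edges of periodic Schr\"odinger operators are generically isolated and nondegenerate}, arXiv:2608.30189.

\bibitem[Th]{Th} L. Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. 33 (1973).

\bibitem[Tr]{Tr} J. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012).

\end{thebibliography}

\end{document}
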